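\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\musrb}{\mu_{\mathrm{SRB}}}

\begin{document}

\title[Maximal Entropy for Billiards with Corners and Cusps]{On the Measure of Maximal Entropy for Dispersing Billiards with Corners and Cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be the collision map of a planar billiard with finite horizon, bounded by finitely many convex $C^2$ walls. Corners, cusps, flat walls and points of zero curvature are allowed. Unless the table is a polygon, we prove that $T$ has positive topological entropy $h_*$ and admits a measure of maximal entropy. If the curvature is positive, we prove that this measure is unique, Bernoulli and fully supported, and that $T$ has at least $Ce^{nh_*}$ periodic points of period $n$ for all large $n$. The same holds when the curvature vanishes somewhere, provided the smooth invariant measure is totally ergodic. Uniqueness was known for disjoint $C^3$ scatterers of positive curvature, by work of Baladi--Demers and of Climenhaga--Day. Our proof rests on the monotonicity of $T$. It needs no distortion bounds, complexity bounds or control of the recurrence to singularities.
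\end{abstract}

\maketitle

\section{Introduction}

\subsection{Measures of Maximal Entropy for Billiards}

Since the work of Margulis \cite{Ma} and Bowen \cite{Bo}, it has been known that a transitive uniformly hyperbolic system has exactly one measure of maximal entropy, and that this measure describes its periodic orbits. Billiard maps are discontinuous and have unbounded derivatives, so this theory does not apply to them.

For Sinai billiards with finite horizon, Baladi and Demers \cite{BD} defined the topological entropy $h_*$ by counting domains of continuity. Under a condition of sparse recurrence to the singularities, they constructed a measure of entropy $h_*$, and proved that it is unique, Bernoulli and fully supported. Rates of mixing were obtained in \cite{DK}, and the flow was treated in \cite{BCD}. Carrand \cite{Ca} gave a direct proof of existence. Climenhaga and Day \cite{CD} then removed sparse recurrence from the existence and uniqueness statements. They proved multiple mixing and left the Bernoulli property open. For the stadium, which has focusing walls, see \cite{St}.

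The works on Sinai billiards all assume that the scatterers are pairwise disjoint, of class $C^3$, and positively curved. The uniqueness proofs in \cite{BD,CD} rest on counting estimates which use uniform expansion and a linear bound on the complexity of the singularities. Several classical tables lie outside this class. At a corner, singular orbits branch, and growth estimates become delicate \cite{DT}. In a cusp, expansion is not uniform, and the smooth measure mixes only polynomially \cite{CM2}. The same happens near points of zero curvature \cite{CZ2}, and for a square with a disc removed \cite{CZ1}.

\subsection{Summary of Main Results}

We consider all tables with finite horizon bounded by finitely many convex $C^2$ walls. Polygons have zero entropy \cite{Ka} and are excluded.

Our first result (Theorem~\ref{thm:exist}) is the variational principle, with the supremum attained, for every such table. Our second result (Theorem~\ref{thm:unique}) is that the measure of maximal entropy is unique, Bernoulli and fully supported for \emph{every dispersing table}, whatever its corners and cusps. For tables whose curvature vanishes somewhere, we reach the same conclusion when the smooth invariant measure is totally ergodic. This covers the square with a disc. A lower bound on the number of periodic orbits follows (Corollary~\ref{cor:per}).

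On the tables of \cite{BD}, this lowers the smoothness required to $C^2$, and gives the Bernoulli property without sparse recurrence.

\subsection{The Method --- Organisation of the Paper}

Section~\ref{sec:full} states the results. Section~\ref{sec:order} shows that pasts and futures are totally ordered, compatibly with the geometry. In Section~\ref{sec:pos} we deduce that a typical orbit of any measure of positive entropy splits into words that can be concatenated freely. We call these words links. Section~\ref{sec:irr} shows that any two such measures are joined by links. For dispersing tables, the point is that a set closed under this relation has a boundary of finite length, which expansion then forces to be negligible. Section~\ref{sec:mme} concludes by counting.

Several ideas are borrowed. We work with the subshift of itineraries, as in \cite{CD}. The ordering of pasts and futures is familiar from pruning fronts \cite{Ha}. Joining measures by crossings follows the use of homoclinic classes in \cite{BCS,LOP}. Lemma~\ref{lem:window} is a version of an estimate of Sinai and Chernov \cite{SC}. The inequality for prefix-free families goes back to Gurevich \cite{Gu}, and gaining entropy by switching between two measures is in the spirit of \cite{PQS}. The proofs use no result of \cite{BD} or \cite{CD}.

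\section{Full Statement of Main Results}\label{sec:full}

\subsection{Definition of the Topological Entropy $h_*$}

A \emph{table} $Q$ is a compact connected surface with boundary, immersed locally isometrically in the plane or in a flat torus. (Immersions let us include scatterers that touch.) Its boundary is a finite union of \emph{walls}. A wall is a compact $C^2$ arc, convex as seen from $Q$, so that its curvature satisfies $\cK\ge0$. Walls meet only at their endpoints, called \emph{corners}. The interior angle at a corner is any number in $[0,2\pi]$, and the value $0$ gives a cusp. By adding corners of angle $\pi$, we arrange that each wall turns by less than $\pi/2$.

We always assume \emph{finite horizon}: the straight segments in $Q$ have bounded length. This is automatic in the plane. We also assume $\cK\not\equiv0$.

The phase space $M$ is the disjoint union, over the walls $A$, of the rectangles $A\times[-\pi/2,\pi/2]$. We use the standard coordinates $(r,\vf)$ of \cite{CM}. A point of the interior of $M$ is \emph{regular} if its ray next meets $\partial Q$ transversally and not at a corner. At regular points the collision map $T$ is $C^1$, and we write $\tau$ for the length of the flight. The map preserves the probability measure $\musrb$ proportional to $\cos\vf\,dr\,d\vf$. We have $T^{-1}=\iota T\iota$, where $\iota(r,\vf)=(r,-\vf)$. Let $M'$ be the set of points whose whole orbit is regular. It has full $\musrb$-measure, and invariant measures for $T$ are always taken on $M'$.

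Lift the flight of a regular point to the universal cover of $Q$. Its \emph{letter} is the pair of lifted walls that it joins, modulo deck transformations. By finite horizon there are finitely many letters. For a word $w$ of length $|w|$, the \emph{cell} $[w]$ is the open set of points whose first $|w|$ flights are regular and spell $w$. The word is \emph{admissible} if $[w]\ne\emptyset$. Let $(X,\sigma)$ be the two-sided subshift defined by the admissible words.

\begin{definition}
$h_*=\lim_{n\to\infty}\frac1n\log\#\{w: |w|=n,\ [w]\neq\emptyset\}$.
\end{definition}

\subsection{The Measure $\mu_*$ of Maximal Entropy}

\begin{theorem}[Existence]\label{thm:exist}
For every table, $0<h_*<\infty$ and
\[
h_*=\max\{h_\mu(T):\mu\text{ is a $T$-invariant probability measure}\}.
\]
For each ergodic measure attaining the maximum, there is $k\ge1$ such that $T^k$ has $k$ ergodic components and is Bernoulli on each.
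\end{theorem}

\begin{theorem}[Uniqueness]\label{thm:unique}
Assume one of the following:
\begin{enumerate}
\item[(D)] $\cK>0$ at every point of every wall;
\item[(E)] $\musrb$ is ergodic for every power of $T$.
\end{enumerate}
Then $T$ has exactly one measure of maximal entropy $\mu_*$. It is Bernoulli, and it charges every nonempty open subset of $M$.
\end{theorem}

\begin{cor}[Counting Periodic Orbits]\label{cor:per}
Under \textup{(D)} or \textup{(E)}, there is $C>0$ such that, for all large $n$, the map $T^n$ has at least $Ce^{nh_*}$ fixed points in $M'$ with distinct itineraries.
\end{cor}

On the tables of \cite{BD}, an ergodic measure that charges orbits through tangencies or added corners is periodic, because only countably many trajectories join two such events. Hence our $h_*$ and $\mu_*$ are those of \cite{BD,CD}.

\subsection{On Conditions (D) and (E)}

Condition (D) involves only the sign of the curvature, and in this case we use no ergodic theorem for billiards. Condition (E) holds whenever $\musrb$ is mixing. Examples are a rectangle with disjoint, positively curved $C^3$ scatterers removed \cite{CZ1}, and the tables with flat points of \cite{CZ2}.

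We do not prove uniqueness for tables that satisfy neither condition. Nor do we obtain rates of mixing, or decide whether $\mu_*$ is adapted in the sense of \cite{BD}.

\section{The Order Structure of the Billiard Map}\label{sec:order}

\subsection{Monotonicity}

For $x,y$ in the same rectangle, write $x\preceq y$ if $r(x)\le r(y)$ and $\vf(x)\le\vf(y)$. Two points are \emph{comparable} if $x\preceq y$ or $y\preceq x$. An \emph{increasing curve} is a nontrivial compact arc in the interior of $M$ that is totally ordered by $\preceq$. Its image under $\iota$ is a \emph{decreasing curve}. With the index $1$ referring to the next collision, we have \cite[Chapter 2]{CM}
\begin{equation}\label{eq:DT}
\cos\vf_1\,dr_1=-\cos\vf\,dr-\tau(\cK\,dr+d\vf),\qquad
d\vf_1=\cK_1\,dr_1-(\cK\,dr+d\vf).
\end{equation}

\begin{lemma}\label{lem:order}
\textup{(a)} The letters starting on a given wall can be totally ordered so that $x\preceq y$, $x\in[a]$ and $y\in[b]$ imply $a\le b$.

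\textup{(b)} If $x\preceq z\preceq y$ and $x,y\in[w]$, then $z\in[w]$. On each cell $[a]$, the map $T$ reverses $\preceq$, so it sends increasing curves to increasing curves.

\textup{(c)} The points whose forward orbit is regular are dense in every increasing curve.
\end{lemma}

\begin{proof}
By convexity of the wall $A$, the rays of two distinct comparable points over $A$ do not meet, except possibly at their origin. The universal cover is a simply connected surface, so the walls other than a given lift of $A$ are linearly ordered along its boundary. Disjoint flights respect this order. This gives (a).

Let $x\preceq z\preceq y$ with $x,y\in[a]$. The flights of $x$ and $y$, together with an arc of each of the two walls, bound a disc that meets the boundary of the cover only in these arcs. The ray of $z$ enters this disc. It cannot meet the two flights or return to $A$, so it leaves through the target wall. It does so transversally, since a tangent ray would stay in the disc and meet the same convex wall again. Thus $z\in[a]$. By \eqref{eq:DT} the entries of $-DT$ are nonnegative, so $T$ reverses $\preceq$ on $[a]$. Now (b) follows by induction.

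If an increasing curve contained an arc of non-regular points, Baire's theorem would give a subarc whose rays all pass through one corner, or are all tangent to one wall. Nearby rays of this subarc would meet, which is impossible. Applying this to all iterates gives (c).
\end{proof}

The \emph{future} $f(x)$ is the sequence of letters of $x,Tx,\dots$, and the \emph{past} is $p(x)=f(\iota x)$. We compare two sequences starting on the same wall at the first index $j\ge0$ where they differ. We use the order of Lemma~\ref{lem:order}(a) if $j$ is even, and the opposite order if $j$ is odd. For a word $w$, the notation $f(x)<w$ means that the flights of $x$ are regular up to a first difference with $w$, and that $f(x)$ is the smaller there. Lemma~\ref{lem:order} gives
\begin{equation}\label{eq:mono}
x\preceq y\ \Longrightarrow\ f(x)\le f(y),\qquad
\iota x\preceq\iota y\ \Longrightarrow\ p(x)\le p(y),
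\end{equation}
whenever the comparisons are defined. On a cell $[a]$, the map $T$ reverses both the order of futures and the order of pasts.

\subsection{Crossing and Trapping}

In the next two lemmas, $u$ and $w$ are words starting on the same wall.

\begin{lemma}[Crossing]\label{lem:cross}
Let $\gamma$ be an increasing curve all of whose points have a past beginning with $u$. Suppose that its endpoints satisfy $f(y_-)<w<f(y_+)$. Let $C\subset[w]$ be connected, and suppose it contains points $z_\pm$ with $p(z_-)<u<p(z_+)$. Then $\gamma\cap C\ne\emptyset$.
\end{lemma}

\begin{proof}
By \eqref{eq:mono}, $C$ avoids the quadrants $\{z\preceq y_-\}$ and $\{z\succeq y_+\}$. The complement of the union of $\gamma$ and these quadrants consists of two disjoint open sets, one above and one below. For $z$ in the upper set there is $y\in\gamma$ with $\iota z\preceq\iota y$, so $z\ne z_+$. In the same way, $z_-$ is not in the lower set. If $C$ missed $\gamma$, it would therefore be disconnected.
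\end{proof}

\begin{lemma}[Trapping]\label{lem:trap}
Let $V$ be the set of points whose past begins with $u$ and whose future begins with $w$. Let $a$ be the first letter of $w$. Suppose that $[a]\cap M'$ contains four points realising the four combinations of $p<u$ or $p>u$ with $f<w$ or $f>w$. Then the closure of $V$ is a compact subset of $[a]$.
\end{lemma}

\begin{proof}
Call the points $y^{\pm\pm}$, the first sign referring to the past. If $r(x)\le r(y)$, then $x\preceq y$ or $\iota x\preceq\iota y$. If $\vf(x)\le\vf(y)$, then $x\preceq y$ or $\iota y\preceq\iota x$. So \eqref{eq:mono} gives, for $z\in V$,
\[
r(y^{--})<r(z)<r(y^{++}),\qquad \vf(y^{+-})<\vf(z)<\vf(y^{-+}).
\]
The reverse inequalities hold for the images under $T$. Hence $V$ and $TV$ stay in compact subsets of the interior of $M$.

Two flights meet at most once in the cover. So the flights of $y^{--}$ and $y^{++}$ are disjoint, and every flight from $V$ lies in the disc between them. This disc meets the boundary only in the two walls of $a$. A limit of flights from $V$ lies in the disc, and is transversal to both walls at points other than corners. It is therefore regular, with letter $a$.
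\end{proof}

\subsection{Expansion}

For a tangent vector with $dr\,d\vf\ge0$, put $\alpha=\cos\vf\,|dr|$ and $\beta=|\cK\,dr+d\vf|$. These are the width and the opening angle of the corresponding beam. By \eqref{eq:DT},
\begin{equation}\label{eq:ab}
\alpha_1=\alpha+\tau\beta,\qquad \beta_1=\beta+2\cK_1|dr_1|.
\end{equation}
The \emph{size} of an increasing curve is the integral of $\alpha+\beta$ along it. Sizes are uniformly bounded, and $T$ never decreases them. Since $\beta\ge\cK\alpha$,
\begin{equation}\label{eq:Lambda}
\text{$T$ multiplies sizes by at least }\Lambda=1+\frac{\ell\kappa}{1+\kappa}\ \text{ where $\cK\ge\kappa$ and $\tau\ge\ell$.}
\end{equation}

\begin{lemma}\label{lem:parallel}
Let $x$ and $y$ be comparable and have the same future. If $\sum_{j\ge0}\tau(T^jx)=\infty$, then $\vf(x)=\vf(y)$.
\end{lemma}

\begin{proof}
The segment from $x$ to $y$ lies in all the cells of their future. Along it, the total length $L_n$ of the first $n$ flights satisfies $|dL_n|\le|dr|+|dr_n|$, by the first variation formula. Since $r$ and $r_n$ are monotone, $L_n$ has bounded oscillation. So $L_n\to\infty$ uniformly on the segment. By \eqref{eq:ab}, $\alpha_n\ge L_n\beta$. As sizes are bounded, $\beta=0$, and so $d\vf=0$.
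\end{proof}

Statements such as this one have a time reversed version, which we use without comment.

\begin{lemma}\label{lem:entropy}
If $\mu$ is $T$-invariant, then $h_\mu(T)$ is the entropy of the image of $\mu$ in $X$. In particular $h_\mu(T)\le h_*$.
\end{lemma}

\begin{proof}
Almost every orbit has infinite length in both time directions. By Lemma~\ref{lem:parallel}, the set of points with the same itinerary as such an orbit lies in a horizontal segment at all times, and $T$ is monotone on it. If $\xi$ is a finite partition into rectangles, this set meets $O(n)$ elements of $\bigvee_{j<n}T^{-j}\xi$. So the entropy relative to the coding is zero, and the Abramov--Rokhlin formula applies.
\end{proof}

\begin{lemma}\label{lem:srbpos}
For $\musrb$, almost every point at which $\cK>0$ belongs to an ergodic component of positive entropy. In particular $h_*>0$.
\end{lemma}

\begin{proof}
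Take a compact arc in the interior of a wall, on which $\cK>0$, and make it a wall by adding two corners. Flights from this arc have length bounded below. Suppose that a word $w$ in the new alphabet contains $N$ such flights. A line of slope $1$ meets $[w]$ in an interval, whose size is at most $C\Lambda^{-N}$ by \eqref{eq:Lambda}. Hence $\musrb([w])\le C\Lambda^{-N}$. Almost every point over the arc returns to it with positive frequency. The Shannon--McMillan--Breiman theorem and Lemma~\ref{lem:entropy} conclude the proof.
\end{proof}

\section{Measures of Positive Entropy}\label{sec:pos}

Call an invariant probability measure $\nu$ on $X$ \emph{non-degenerate} if almost all its ergodic components have positive entropy. We fix such a $\nu$ in this section.

Let $\nu^u_\omega$ be the conditional measure given $(\omega_j)_{j<0}$, and $\nu^s_\omega$ the conditional measure given $(\omega_j)_{j\ge0}$. With $I(\omega)=-\log\nu^u_\omega([\omega_0])$, we have
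\begin{equation}\label{eq:info}
-\log\nu^u_\omega([\omega_0\cdots\omega_{n-1}])=\sum_{j<n}I(\sigma^j\omega).
\end{equation}
This tends to infinity almost surely. So $\nu^u_\omega$ has no atoms, and neither has $\nu^s_\omega$. It follows that the $\nu^u_\omega$-mass of the futures smaller than that of $\omega$ is uniformly distributed in $[0,1]$, and likewise for pasts.

The word \emph{typical} refers to an invariant set of full measure on which all our almost sure statements hold. We choose it to have full conditional measure at each of its points.

\subsection{Typical Itineraries}

An \emph{unstable curve} of $x$ is an increasing curve all of whose points have the past of $x$. A \emph{stable curve} of $x$ is a decreasing curve all of whose points have the future of $x$.

\begin{proposition}\label{prop:typical}
\textup{(a)} A typical $\omega$ is the itinerary of exactly one point $x\in M'$. The set of points that agree with $\omega$ on $[-n,n]$ shrinks to $x$ as $n\to\infty$.

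\textup{(b)} If $x$ is typical, no two distinct comparable points have the future of $x$.

\textup{(c)} Two distinct typical points with the same past are the endpoints of an unstable curve. Some backward image of this curve contains a point where $\cK>0$.
\end{proposition}

\begin{proof}
(a) Since the conditional measures have no atoms, there are typical sequences that agree with $\omega$ on $(-\infty,0]$ and have a smaller, or a larger, future. Each of them agrees on $[0,\infty)$ with sequences having a smaller, or a larger, past. Realise long subwords of these four sequences by points of $M'$. Lemma~\ref{lem:trap} then applies to a long central word of $\omega$. By invariance it applies at every time.

Hence the closures of the sets in (a) decrease to a nonempty compact set $Z(\omega)$, which consists of the points of $M'$ with itinerary $\omega$. The minimum of $\tau$ on $Z(\omega)$ is positive. By Poincar\'e recurrence, all these orbits have infinite length in both directions. By Lemmas~\ref{lem:parallel} and~\ref{lem:order}(b), $Z(\omega)$ is a point or a horizontal segment. Lemma~\ref{lem:parallel} also shows that points of $Z(\omega)$ and $Z(\omega')$ are comparable when $\omega$ and $\omega'$ are typical with the same past.

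If $Z(\omega)$ were a segment with positive probability, then for some past there would be uncountably many such segments. They would be disjoint, and all their points would be pairwise comparable. Their projections to the $r$-axis would then have disjoint interiors, which is impossible.

(b) The segment joining two such points stays in the cells of the future of $x$. Every central word of $\omega$ recurs in that future. By (a), the forward images of the segment have arbitrarily small size. But $T$ does not decrease sizes.

(c) Let $x,x'$ be the two points. As noted above, $T^{-m}x$ and $T^{-m}x'$ are comparable for every $m$. The image under $T^m$ of the segment joining them is an increasing curve $\gamma_m$ from $x$ to $x'$. For $1\le j\le m$, the curve $T^{-j}\gamma_m$ lies in the order interval between $T^{-j}x$ and $T^{-j}x'$, which is a compact subset of a cell. So any limit $\gamma$ of the $\gamma_m$ is an unstable curve.

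As in (b), the backward images of $\gamma$ have arbitrarily small size. Suppose that $\cK=0$ on $\gamma$ and on all these images. By \eqref{eq:ab}, $\int\beta$ is the same for all of them, hence zero. Then $\int\alpha$ is the same for all of them, hence zero. This is absurd.
\end{proof}

From now on we identify typical sequences with their points. We write $x_{[s,t)}$ for the word spelled by the flights of $T^sx,\dots,T^{t-1}x$.

\subsection{Links}

\begin{definition}
A \emph{base} is a pair $c=(c^-,c^+)$ of words of the same length $L$, starting on the same wall. Let $\cW(c)$ be the set of increasing curves all of whose points have a past beginning with $c^-$, and whose endpoints satisfy $f(y_-)<c^+<f(y_+)$. We only consider bases with $\cW(c)\neq\emptyset$. A word $w$ is a \emph{link} from $c$ to $c'$ if every curve of $\cW(c)$ has a subcurve in $[w]$ that $T^{|w|}$ maps onto a curve of $\cW(c')$.
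\end{definition}

Links are admissible, and a link from $c$ to $c'$ followed by a link from $c'$ to $c''$ is a link from $c$ to $c''$.

\begin{lemma}\label{lem:marks}
There are a base $c$ and a set $H$ with $\nu(H)>0$ such that the following holds. Points of $H$ have past beginning with $c^-$ and future beginning with $c^+$, and return times to $H$ are at least $L$. If $x\in H$, $T^nx\in H$ and $w=x_{[0,n)}$, then:
\begin{itemize}
\item[$(*)$] every increasing curve whose points have past beginning with $c^-$, and whose endpoints satisfy $f(y_-)<w<f(y_+)$, has a subcurve in $[w]$ that $T^n$ maps onto a curve of $\cW(c)$.
\end{itemize}
In particular $w$ is a link from $c$ to $c$.
\end{lemma}

\begin{proof}
Let $A_L$ be the set of $\omega$ for which $\nu^u_\omega$ gives mass greater than $1/10$ both to the futures smaller than $\omega_{[0,L)}$ and to the larger ones. Let $B_L$ be the set of $\omega$ for which $\nu^s_\omega$ fails to charge both sides of the past word of length $L$ of $\omega$. Then $\nu(A_L)\to4/5$ and $\nu(B_L)\to0$ as $L\to\infty$.

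By Doob's maximal inequality, outside a set of measure $10\nu(B_L)$ we have
\begin{equation}\label{eq:doob}
\nu\big(B_L\mid(\omega_j)_{j<n}\big)<1/10\qquad\text{for all }n\ge0.
\end{equation}
Fix $L$ large. Choose a set $H\subset A_L$ of positive measure, made of typical points satisfying \eqref{eq:doob}, on which the past and future words of length $L$ are constant. These words define $c$. Since $\nu$ is aperiodic, we can shrink $H$ so that its return times are at least $L$. The definition of $A_L$ and Proposition~\ref{prop:typical}(c) give $\cW(c)\ne\emptyset$.

Let $x,T^nx\in H$. Since $T^nx\in A_L$, and by \eqref{eq:doob}, there are typical points $x_\pm\notin B_L$ which agree with $x$ on $(-\infty,n)$ and satisfy $f(T^nx_-)<c^+<f(T^nx_+)$. As $x_\pm\notin B_L$, there are typical points with the future of $x_\pm$ and with pasts on either side of $c^-$. Join them by a stable curve $C_\pm$.

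By Lemma~\ref{lem:cross}, a curve as in $(*)$ meets both $C_-$ and $C_+$. The subcurve between the two intersection points lies in $[w]$, by Lemma~\ref{lem:order}(b). Its image belongs to $\cW(c)$, since $n\ge L$.
\end{proof}

We apply the lemma repeatedly to the invariant set of points whose orbits have not yet been covered. After countably many steps, almost every orbit visits exactly one of the sets $H$, and it does so infinitely often in both directions. We call its points \emph{marked}. We write $c(x)$ for the corresponding base, and call the times $t$ with $T^tx\in H$ the \emph{marks} of $x$. An ergodic measure has a single base.

The next lemma turns a single intersection into a link.

\begin{lemma}[Connection]\label{lem:connect}
Let $x$ and $y$ be marked points, possibly for different measures. Suppose that an unstable curve $\gamma$ of $x$ has an interior point $z$ with the future of $y$. Then there are marks $s<0$ of $x$ and $t>0$ of $y$ such that $x_{[s,0)}\,y_{[0,t)}$ is a link from $c(x)$ to $c(y)$.
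\end{lemma}

\begin{proof}
Write $c=c(x)$ and $c'=c(y)$. Fix a large mark $t_0$ of $y$. By Lemma~\ref{lem:order}(c), we can choose a subcurve $\gamma'\subset\gamma\cap[y_{[0,t_0)}]$ around $z$ whose endpoints have regular forward orbits. By Proposition~\ref{prop:typical}(b), their futures lie strictly on either side of $f(y)$. Take a mark $t>t_0$ later than both first differences, and apply $(*)$ to $T^{t_0}\gamma'$. We obtain points $z_\pm\in\gamma$ whose futures begin with $y_{[0,t)}e_\pm$, for some words $e_-<c'^+<e_+$.

Fix a mark $s_0$ of $x$, so negative that $x_{[s_0,0)}$ begins with $c^+$. Let $D_\pm$ be a small disc around $T^{s_0}z_\pm$, contained in the cell of the word $x_{[s_0,0)}y_{[0,t)}e_\pm$. Its centre has the past of $T^{s_0}x$. By \eqref{eq:mono} and Proposition~\ref{prop:typical}(b) in reversed time, $D_\pm$ contains points of $M'$ whose pasts lie strictly on either side of this past. Take a mark $s<s_0$ earlier than all four first differences.

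Every curve of $\cW(c)$ has a subcurve that follows the link $x_{[s,s_0)}$ and is mapped to a curve of $\cW(c)$. By Lemma~\ref{lem:cross}, this image meets $D_-$ and $D_+$. The part between the two discs follows $x_{[s_0,0)}y_{[0,t)}$, and is mapped to a curve of $\cW(c')$.
\end{proof}

\section{Irreducibility}\label{sec:irr}

The goal of this section is the following statement.

\begin{proposition}\label{prop:irr}
Assume \textup{(D)} or \textup{(E)}. If $c$ and $c'$ are bases of non-degenerate measures, then there are links from $c$ to $c'$ of every sufficiently large length.
\end{proposition}

Under either hypothesis, $\musrb$ is non-degenerate, by Lemma~\ref{lem:srbpos}. So $\musrb$-almost every point is marked. We call the corresponding bases \emph{smooth}.

\subsection{Long Unstable Curves for $\musrb$}

Call $\Omega\subset M$ a \emph{window} if there are $\kappa,\ell>0$ such that $\cK\ge\kappa$ and $\tau\ge\ell$ along every sufficiently small increasing curve that meets $\Omega$ and lies in one cell. Here smallness refers to size. For example, a compact subset of the interior of $M$ on which $\cK>0$ is a window.

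\begin{lemma}\label{lem:window}
Let $\Omega$ be a window. There is $C$ such that, for small $\ve$, all $x\in\Omega$ outside a set of $\musrb$-measure $C\ve$ lie on an unstable curve that is contained in one cell and has size $\ve$ on each side of $x$.
\end{lemma}

\begin{proof}
Given a wall, call an oriented line \emph{singular} if it is tangent to, or passes through an endpoint of, that wall or one of the finitely many lifted walls that a flight from it can reach. In the space of oriented lines, the singular ones form finitely many Lipschitz graphs over the direction, and $\musrb$ is a multiple of the standard area. So the points whose outgoing line is within $\delta$ of a singular line have measure at most $C\delta$. Along an increasing curve, the outgoing line moves by at most $C_0$ times the size.

Let $\Lambda$ be given by \eqref{eq:Lambda}, and put $N_j(x)=\#\{1\le i\le j:T^{-i}x\in\Omega\}$. Call $x\in\Omega\cap M'$ \emph{good} if, for all $j\ge0$, the line of $T^{-j}x$ is at distance more than $2C_0\ve\Lambda^{-N_j(x)}$ from the singular lines. For fixed $N$, the map $(x,j)\mapsto T^{-j}x$ is injective on the pairs with $N_j(x)=N$. Indeed, $x$ is the $(N+1)$-th visit to $\Omega$ of the forward orbit of $T^{-j}x$, counting time zero. As $T$ preserves $\musrb$, the points that are not good have measure at most $\sum_NC\ve\Lambda^{-N}\le C'\ve$.

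Let $x$ be good and $m\ge1$. Grow a segment of slope $1$ from $T^{-m}x$, in either direction. Stop when its image under $T^m$ has size $\ve$, or when one of its images up to time $m$ reaches a singular line. Until then, the image through $T^{-j}x$ has size at most $\ve\Lambda^{-N_j(x)}$, by \eqref{eq:Lambda}. So no singular line is reached, and size $\ve$ is attained.

Let $m\to\infty$ along a subsequence. For each $j$, the images through $T^{-j}x$ stay in a compact subset of a cell. The limit is therefore the required unstable curve.
\end{proof}

\subsection{Smooth Bases}

\begin{lemma}\label{lem:smooth}
Proposition~\ref{prop:irr} holds for smooth bases.
\end{lemma}

\begin{proof}
Under (E) there is only one smooth base. The return times to its set $H$ have greatest common divisor $1$, by total ergodicity, and the claim follows.

Assume (D), so that $\cK\ge\kappa>0$. Fix a smooth base $c_0$, and let $k$ be the greatest common divisor of the lengths of the links from $c_0$ to itself. For $j\in\mathbb Z/k\mathbb Z$, let $E_j$ be the set of marked $x$ for which there are a mark $t$ and a link from $c_0$ to $c(x)$ of length congruent to $t+j$.

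If this holds for one mark, it holds for all later marks, by appending a link. It then holds for every mark, since by recurrence each residue class that contains a mark contains arbitrarily late ones. The map $T$ permutes the sets $E_j$ cyclically. Lemma~\ref{lem:connect} shows:
\begin{equation}\label{eq:closed}
\begin{gathered}
\text{if $x\in E_j$, if $y$ is marked, and if an unstable curve of $x$}\\
\text{has an interior point with the future of $y$, then $y\in E_j$.}
\end{gathered}
\end{equation}

\smallskip\noindent
\emph{Step 1: Finite perimeter.} A \emph{section} $R$ is a small open rectangle of oriented lines. It consists of the lines that cross a short segment in the interior of $Q$ in a direction close to its normal. We use the position $\rho$ on the segment and the direction $\theta$ as coordinates, and we identify a flight crossing $R$ with its line. In these coordinates $\musrb$ is equivalent to Lebesgue measure, with bounded densities.

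The flights crossing $R$ form a window, and so do their time reversals. Apply Lemma~\ref{lem:window} to both. Outside a set of area $C\ve$, each point of $R$ lies on an unstable curve and on a stable curve, each extending a distance at least $\ve/C$ on both sides. By \eqref{eq:ab} and $\cK\ge\kappa$, their slopes $d\theta/d\rho$ lie in $[C^{-1},C]$ and $[-C,-C^{-1}]$ respectively.

Suppose that $x$ and $y$ are two such marked points, at distance at most a small multiple of $\ve$. Then the unstable curve of each crosses the stable curve of the other. By \eqref{eq:closed}, they belong to the same sets $E_j$. Therefore, for small translations $v$,
\[
\int_{R\cap(R-v)}|1_{E_j}(x+v)-1_{E_j}(x)|\,dx\le C|v|.
\]
So $E_j$ has finite perimeter in $R$. Let $\Gamma$ be the union of the measure-theoretic boundaries of the $E_j$. By the theorems of De Giorgi and Federer \cite[Chapter 5]{EG}, $\Gamma$ is rectifiable and has finite length in each section.

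\smallskip\noindent
\emph{Step 2: A finite family of sections.} Choose $\ell_1$ so small that every flight shorter than $\ell_1$ joins two adjacent walls near their common corner. Consecutive flights of this kind use the same corner.

There is $\delta>0$ such that every flight of length at least $\ell_1$ has a point at distance at least $\delta$ from $\partial Q$. Otherwise a limit of such flights would be a segment in $\partial Q$, contradicting (D). So we can choose finitely many sections such that every such flight crosses one of them. A regular forward orbit then either crosses these sections infinitely often, or eventually alternates between two walls.

\smallskip\noindent
\emph{Step 3: $\Gamma$ has zero length.} Suppose that $\Gamma$ has positive length in a section $R$, and add $R$ to the family. Then $\Gamma$ has a subset $\Gamma_0$ of positive length, contained in a $C^1$ curve, on which $d\rho\,d\theta$ has a constant sign in the weak sense. We treat $d\rho\,d\theta\ge0$. The other case is the same in reversed time.

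The tangents to $\Gamma_0$ describe beams that never focus in the future. The lines whose forward orbit is not regular lie on countably many curves, whose tangents describe beams that focus at a corner or a tangency. So these lines meet $\Gamma_0$ in a set of zero length.

There are countably many eventually alternating futures, and each is also taken on a null subset of $\Gamma_0$. If not, at the next collision we would find two comparable points with the same future and different values of $r$. Along the segment joining them, \eqref{eq:ab} shows that $\int\beta$ would grow at each collision by at least $2\kappa\int\alpha$. Here $\int\alpha$ is positive and nondecreasing, which contradicts the boundedness of sizes.

So almost every point of $\Gamma_0$ crosses the family infinitely often. Map it to the $N$-th later flight that crosses the family. This map is injective. On countably many pieces it is the restriction of a local $C^1$ diffeomorphism between sections, which permutes the $E_j$ and hence preserves $\Gamma$. By \eqref{eq:Lambda}, it expands the length of $\Gamma_0$ by at least $C^{-1}\Lambda^N$. For large $N$ this contradicts Step 1.

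\smallskip\noindent
\emph{Step 4: Conclusion.} Each $E_j$ has zero perimeter in each section, so $1_{E_j}$ is almost everywhere constant there. Regard $1_{E_j}$ as a function of the position and direction of the moving particle. It is then locally constant almost everywhere on the connected set $\operatorname{int}Q\times S^1$, hence almost everywhere constant.

The set $E_0$ contains the set $H$ of $c_0$, so it has full measure. Thus $c_0$ is linked to every smooth base. Moreover, for almost every $x\in H$, the point $Tx$ lies in $E_0$ and has the mark $-1$. So some link from $c_0$ to itself has length congruent to $-1$ modulo $k$, and $k=1$. Since $c_0$ was arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:irr}}

Let $c$ be a base of a non-degenerate measure. By Lemma~\ref{lem:smooth}, it suffices to find a link from $c$ to a smooth base, and one from a smooth base to $c$.

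The marked points with base $c$ have uncountably many distinct pasts. By Proposition~\ref{prop:typical}(c), after moving these points backward we get uncountably many unstable curves that have distinct pasts and meet $\{\cK>0\}$. These curves are pairwise disjoint. By countability, there are $\delta>0$ and a compact rectangle $\Omega$ in the interior of $M$, on which $\cK>0$, such that infinitely many of the curves have an arc of length $\delta$ well inside $\Omega$.

Flights to and from $\Omega$ have length bounded below. So by \eqref{eq:DT}, unstable curves in $\Omega$ have slopes in $[C^{-1},C]$, and stable curves have slopes in $[-C,-C^{-1}]$.

Take $N$ of the arcs. Let $U$ be the set of points within $\eta\ve$ of the middle half of one of them, where $\eta>0$ is a small constant depending only on $\Omega$. For small $\ve$, we have $\musrb(U)\ge C^{-1}N\delta\eta\ve$. By Lemma~\ref{lem:window} in reversed time, the points of $\Omega$ without a stable curve of size $\ve$ on each side have measure at most $C\ve$. These constants do not depend on $N$.

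So for large $N$ and small $\ve$, some point $y\in U$ that is marked for $\musrb$ has such a stable curve. This curve crosses one of the $N$ arcs at an interior point. Lemma~\ref{lem:connect} gives a link from $c$ to the smooth base $c(y)$.

For the other direction, use $N$ disjoint stable curves of marked points with base $c$. The same estimate gives a point, marked for $\musrb$, with an unstable curve that crosses one of them. Apply Lemma~\ref{lem:connect} again. \qed

\section{The Measure $\mu_*$}\label{sec:mme}

\subsection{Existence and Gibbs Bounds (Theorem~\ref{thm:exist})}

The subshift $X$ has finite entropy $h_*$ and has an ergodic measure $\nu$ of maximal entropy. By Lemma~\ref{lem:srbpos}, $h_*>0$. Proposition~\ref{prop:typical}(a) therefore identifies $\nu$ with a $T$-invariant measure of entropy $h_*$. With Lemma~\ref{lem:entropy}, this proves the variational principle. It also identifies the measures of maximal entropy of $T$ with those of $X$.

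Let $c$ and $H$ be given by Lemma~\ref{lem:marks} for $\nu$. Let $F$ be a family of links from $c$ to $c$, none of which is a prefix of another. Distinct concatenations of elements of $F$ are distinct admissible words. The definition of $h_*$ thus forces
\begin{equation}\label{eq:kraft}
\sum_{w\in F}e^{-|w|h_*}\le1.
\end{equation}
In particular, there are at most $e^{nh_*}$ links from $c$ to $c$ of length $n$.

\begin{lemma}\label{lem:gibbs}
There are $H'\subset H$ with $\nu(H')>0$ and $C_1<\infty$ such that
\begin{equation}\label{eq:gibbs}
\nu^u_x([x_{[0,n)}])\le C_1e^{-nh_*}\qquad\text{for almost all }x\in H\cap T^{-n}H'.
\end{equation}
Consequently, for every measurable $Y\subset H\cap T^{-n}H'$,
\begin{equation}\label{eq:count}
\#\{x_{[0,n)}:x\in Y\}\ge C_1^{-1}\nu(Y)e^{nh_*}.
\end{equation}
\end{lemma}

\begin{proof}
Put $D_n(x)=-\log\nu^u_x([x_{[0,n)}])-nh_*$. By \eqref{eq:info}, this is a Birkhoff sum of $I-h_*$, which has mean zero.

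Fix a past and $b>0$. Among the links $w$ from $c$ to $c$ whose conditional measure is less than $e^{-b-|w|h_*}$, keep those that have no proper prefix of the same kind. By \eqref{eq:kraft}, their total conditional measure is at most $e^{-b}$. It follows that
\[
\Phi(x)=\sup\{D_n(x):n\ge0,\ T^nx\in H\}
\]
is finite almost everywhere on $H$. It is also nonnegative.

Let $T_H$ be the first return map to $H$, and let $n_i$ be the $i$-th return time. The function $g=\Phi-\Phi\circ T_H-D_{n_1}$ is nonnegative, and
\[
\frac1m\sum_{i<m}g\circ T_H^i\le\frac{\Phi-D_{n_m}}{m}\longrightarrow0\qquad\text{almost everywhere}.
\]
So $g=0$ almost everywhere. Therefore $D_n=\Phi-\Phi\circ T^n\ge-\Phi\circ T^n$ at every return time $n$. This gives \eqref{eq:gibbs}, with $H'=\{\Phi\le\log C_1\}$ and $C_1$ large. Integrating over pasts gives \eqref{eq:count}.
\end{proof}

The argument that bounded $\Phi$ also applies to the unconditioned law $\nu^+$ of the future. For almost every $x\in H$, it gives $\nu^+([x_{[0,n)}])\ge C(x)^{-1}e^{-nh_*}$ at all return times $n$. By \eqref{eq:gibbs}, the ratio
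\[
\nu^u_x([x_{[0,n)}])\,/\,\nu^+([x_{[0,n)}])
\]
is bounded along a subsequence. This ratio tends to infinity almost everywhere on the part of $\nu^u_x$ that is singular to $\nu^+$. So $\nu$ is not singular to the product of the laws of the past and the future.

We now use a theorem of Berbee \cite{Be} (see also \cite[\S4]{Br}). It states that if an ergodic stationary process has this property, then for some $k\ge1$ the $k$-th power of the shift has $k$ ergodic components, on each of which the process is weak Bernoulli. Weak Bernoulli processes are Bernoulli \cite{FO}. This completes the proof of Theorem~\ref{thm:exist}. \qed

\subsection{Uniqueness and the Bernoulli Property}

Assume (D) or (E). Let $\nu_1,\nu_2$ be ergodic measures of maximal entropy, possibly equal. Let $c_1,c_2$ be their bases, and $H_1',H_2'$ the sets of Lemma~\ref{lem:gibbs}. Let $k$ be a common multiple of their periods in Theorem~\ref{thm:exist}. Choose a $\sigma^k$-ergodic component $m_i$ of $\nu_i$ with $m_i(H_i')>0$. It is mixing for $\sigma^k$. We claim that
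\begin{equation}\label{eq:claim}
\sigma^j_*m_2=m_1\qquad\text{for all }j.
\end{equation}

Suppose that this fails for some $j$. Choose a word $v$ whose cylinder has different masses for $m_1$ and $\sigma^j_*m_2$, and let $3\eta$ be the absolute value of the difference. By Proposition~\ref{prop:irr}, there are a link $u$ from $c_1$ to $c_2$ with $|u|\equiv-j\pmod k$, and a link $u'$ from $c_2$ to $c_1$.

Fix a large integer $J$, and let $n$ be a large multiple of $k$. For $1\le i<J$, consider the words
\[
w\,u\,w'\,u',\qquad |w|=in,\quad|w'|=(J-i)n,
\]
chosen as follows.
\begin{itemize}
\item $w=x_{[0,in)}$ for some $x\in H_1'\cap T^{-in}H_1'$. In each of its $i$ blocks of length $n$, the frequency of $v$ among the positions congruent to $0$ modulo $k$ is within $\eta$ of $m_1([v])$.
\item $w'$ is obtained in the same way from $H_2'$. In each of its blocks, the frequency of $v$ among the positions congruent to $j$ is within $\eta$ of $\sigma^j_*m_2([v])$.
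\end{itemize}
By mixing, the ergodic theorem and \eqref{eq:count}, there are at least $\zeta e^{inh_*}$ choices of $w$ and $\zeta e^{(J-i)nh_*}$ choices of $w'$. Here $\zeta>0$ does not depend on $J$, once $n$ is large in terms of $J$.

All these words are links from $c_1$ to $c_1$, of the same length $Jn+|u|+|u'|$. Words with different values of $i$ are distinct. Indeed, the frequency of $v$ among the positions congruent to $0$ shows, for each block, whether it comes from $w$ or from $w'$. By \eqref{eq:kraft},
\begin{equation}\label{eq:contra}
(J-1)\zeta^2e^{Jnh_*}\le e^{(Jn+|u|+|u'|)h_*}.
\end{equation}
This is false for large $J$, which proves \eqref{eq:claim}.

Averaging \eqref{eq:claim} over $j$ gives $\nu_2=m_1$, and hence $\nu_1=\nu_2=m_1$. So there is only one ergodic measure of maximal entropy, and therefore only one such measure $\mu_*$. Its period is $1$, so it is Bernoulli.

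\subsection{Full Support --- Periodic Orbits}

Let $c$ be the base of $\mu_*$, and suppose that $\mu_*([v])=0$ for an admissible word $v$. Take a point of $[v]$ that is marked for $\musrb$. The word between two distant marks of this point is a link containing $v$. By Proposition~\ref{prop:irr}, we can extend it to a link $u$ from $c$ to $c$.

Consider the links $wuw'$ with $|w|=in$ and $|w'|=(J-i)n$, where $w$ and $w'$ are supplied by \eqref{eq:count}. We may take them to contain no copy of $v$. For large $n$, the position of the first copy of $v$ then determines $i$. We obtain the same contradiction as in \eqref{eq:contra}.

So $\mu_*$ charges every cell. By Proposition~\ref{prop:typical}(a) for $\musrb$, every nonempty open set contains an iterate of a cell. This completes the proof of Theorem~\ref{thm:unique}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:per}]
By mixing and \eqref{eq:count}, for all large $n$ there are at least $Ce^{nh_*}$ words $w=x_{[0,n)}$ with $x\in H\cap T^{-n}H'$. Each is a link from $c$ to $c$, so the periodic sequence $w^\infty$ lies in $X$.

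The endpoints of the curves $C_\pm$ in the proof of Lemma~\ref{lem:marks} are four points of $[w]\cap M'$. Their pasts lie on either side of $c^-$, and their futures after time $n$ lie on either side of $c^+$, in all four combinations. So Lemma~\ref{lem:trap} applies to $w^\infty$ at every time.

As in Proposition~\ref{prop:typical}(a), the points of $M'$ with itinerary $w^\infty$ form a single point or a compact segment. The map $T^n$ sends this set continuously to itself, and so has a fixed point in it.
\end{proof}

\begin{thebibliography}{BCD}

\bibitem[BCD]{BCD} V. Baladi, J. Carrand, M. F. Demers, \emph{Measure of maximal entropy for finite horizon Sinai billiard flows}, arXiv:2209.00982.

\bibitem[BD]{BD} V. Baladi, M. F. Demers, \emph{On the measure of maximal entropy for finite horizon Sinai billiard maps}, J. Amer. Math. Soc. \textbf{33} (2020), 381--449.

\bibitem[Be]{Be} H. C. P. Berbee, \emph{Random Walks with Stationary Increments and Renewal Theory}, Math. Centre Tracts 112, Amsterdam, 1979.

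\bibitem[Bo]{Bo} R. Bowen, \emph{Some systems with unique equilibrium states}, Math. Systems Theory \textbf{8} (1974), 193--202.

\bibitem[Br]{Br} R. C. Bradley, \emph{Basic properties of strong mixing conditions. A survey and some open questions}, Probab. Surveys \textbf{2} (2005), 107--144.

\bibitem[BCS]{BCS} J. Buzzi, S. Crovisier, O. Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. \textbf{195} (2022), 421--508.

\bibitem[Ca]{Ca} J. Carrand, \emph{A direct proof of the existence of MME for finite horizon Sinai billiards}, arXiv:2403.13626.

\bibitem[CM]{CM} N. Chernov, R. Markarian, \emph{Chaotic Billiards}, Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

\bibitem[CM2]{CM2} N. Chernov, R. Markarian, \emph{Dispersing billiards with cusps: slow decay of correlations}, Comm. Math. Phys. \textbf{270} (2007), 727--758.

\bibitem[CZ1]{CZ1} N. Chernov, H.-K. Zhang, \emph{Billiards with polynomial mixing rates}, Nonlinearity \textbf{18} (2005), 1527--1553.

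\bibitem[CZ2]{CZ2} N. Chernov, H.-K. Zhang, \emph{A family of chaotic billiards with variable mixing rates}, Stoch. Dyn. \textbf{5} (2005), 535--553.

\bibitem[CD]{CD} V. Climenhaga, J. Day, \emph{Every finite horizon Sinai billiard map has a unique measure of maximal entropy}, arXiv:2604.25881.

\bibitem[DK]{DK} M. F. Demers, A. Korepanov, \emph{Rates of mixing for the measure of maximal entropy of dispersing billiard maps}, arXiv:2204.04684.

\bibitem[DT]{DT} J. De Simoi, I. P. T\'oth, \emph{An expansion estimate for dispersing planar billiards with corner points}, Ann. Henri Poincar\'e \textbf{15} (2014), 1223--1243.

\bibitem[EG]{EG} L. C. Evans, R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem[FO]{FO} N. A. Friedman, D. S. Ornstein, \emph{On isomorphism of weak Bernoulli transformations}, Adv. Math. \textbf{5} (1970), 365--394.

\bibitem[Gu]{Gu} B. M. Gurevich, \emph{Shift entropy and Markov measures in the space of paths of a countable graph}, Dokl. Akad. Nauk SSSR \textbf{192} (1970), 963--965.

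\bibitem[Ha]{Ha} K. T. Hansen, \emph{Symbolic dynamics I. Finite dispersive billiards}, Nonlinearity \textbf{6} (1993), 753--769.

\bibitem[Ka]{Ka} A. Katok, \emph{The growth rate for the number of singular and periodic orbits for a polygonal billiard}, Comm. Math. Phys. \textbf{111} (1987), 151--160.

\bibitem[LOP]{LOP} Y. Lima, D. Obata, M. Poletti, \emph{Measures of maximal entropy for non-uniformly hyperbolic maps}, preprint, 2024.

\bibitem[Ma]{Ma} G. A. Margulis, \emph{On Some Aspects of the Theory of Anosov Systems}, Springer, 2004.

\bibitem[PQS]{PQS} K. Petersen, A. Quas, S. Shin, \emph{Measures of maximal relative entropy}, Ergodic Theory Dynam. Systems \textbf{23} (2003), 207--223.

\bibitem[SC]{SC} Ya. G. Sinai, N. I. Chernov, \emph{Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls}, Russian Math. Surveys \textbf{42} (1987), 181--207.

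\bibitem[St]{St} \emph{Bunimovich Stadium map: existence and uniqueness of MME via geometric methods}, preprint, arXiv:2612.34738.

\end{thebibliography}

\end{document}
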